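# Optimally stable matrix completion by log-determinant reweighting

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a polynomial-time algorithm that recovers an $n\times n$ matrix of rank $r$ and coherence $\mu$ from $O(\mu rn\log n)$ random entries under arbitrary noise, with error at most an absolute constant times the noise level. The noise may be chosen after the sample is seen. An $\Omega(1/(\mu r))$ fraction of the observations in every row and column may also be corrupted arbitrarily. The sample size, the error and the corruption level are all optimal up to constants, and none depends on the condition number.

This settles a problem raised by Kelner, Li, Liu, Sidford and Tian. Previous polynomial-time guarantees lost a factor $\sqrt n$, or a factor $r^{1.5+o(1)}$ with $nr^{2+o(1)}$ samples and noise fixed in advance. The algorithm builds on the smoothed log-determinant reweighting of Kümmerle and Mayrink Verdun.

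## 1. Introduction

### 1.1 Setting

Let $M\in\mathbb R^{n_1\times n_2}$, $n=n_1+n_2$ and $n_0=\min(n_1,n_2)$. Let $P_U,P_V$ be the orthogonal projections onto the column and row spaces of $M$. Put $Q_U=\mathrm{Id}-P_U$ and $Q_V=\mathrm{Id}-P_V$.

For $1/n_0\le\nu\le1$, call $M$ **$\nu$-incoherent** if every diagonal entry of $P_U$ and $P_V$ is at most $\nu$. A matrix of rank $r$ and standard coherence $\mu$ satisfies this with $\nu=\min(1,\mu r/n_0)$.

The sample $\Omega$ contains each position independently with probability $p$. For a set $\Gamma$ of positions, $P_\Gamma$ zeroes all entries outside $\Gamma$. A *line* is a row or a column. A set has *degree at most $k$* if it has at most $k$ positions in each line.

We write $\|\cdot\|_F$, $\|\cdot\|$, $\|\cdot\|_*$ and $\|\cdot\|_\infty$ for the Frobenius, operator, nuclear and entrywise maximum norms. The letter $C$ denotes absolute constants.

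### 1.2 Previous results

**No noise.** Order $\mu rn\log n$ samples are necessary [CT]. Hariri [Ha] and Yan et al. [Y+] recently showed that this many suffice, improving on Ding and Chen [DC]. Cai, Lu and You [CLY] give fast methods with extra logarithmic factors.

**Arbitrary noise.** If the observations are perturbed by a matrix $N$ supported on $\Omega$, the natural noise level is $\eta=\|N\|_F/\sqrt p$. Candès and Plan [CP] proved that nuclear norm minimization has error $O(\sqrt{n_0}\,\eta)$. Krahmer and Stöger [KS] showed that a dimension factor is intrinsic to the geometry of that program.

Kelner et al. [K+] obtained the first dimension-independent bound. In their model one samples $M+N_0$, where $N_0$ is fixed in advance and $\|N_0\|_F\le\Delta$. They list noise tolerance among the key open problems, and note that they know no information-theoretic barrier to error $O(\Delta)$.

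| Source | Noise | Samples | Error |
|---|---|---|---|
| [CP] | may depend on $\Omega$ | $\tilde O(nr)$ | $O(\sqrt{n_0}\,\eta)$ |
| [K+] | fixed in advance | $\tilde O(nr^{2+o(1)})$ | $r^{1.5+o(1)}\Delta$ |
| **Theorem 1** | may depend on $\Omega$, plus outliers | $O(\mu rn\log n)$ | $O(\eta)$ |
| **Corollary 2** | fixed in advance | $O(\mu rn\log n)$ | $O(\Delta)$ |

The first two rows assume polylogarithmic coherence.

Sharper bounds were known under further assumptions. Keshavan, Montanari and Oh [KMO] obtain error $O(\kappa^2\sqrt r\|N\|/p)$, where $\kappa$ is the condition number. They need the noise to be small relative to the least nonzero singular value. Chen et al. [C+] treat independent random noise, with a sample size that depends on $\kappa$ and is superlinear in $r$.

**Outliers.** With all entries observed, a fraction of order $1/(\mu r)$ of each line can be corrected [HKZ]. Cherapanamjeri, Gupta and Jain [CGJ] reach this fraction from a number of samples quadratic in $r$, for outliers fixed before sampling. The bound for dense noise in stable principal component pursuit [Z+] loses a dimension factor.

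### 1.3 New results

**Theorem 1.** There are absolute constants $c,C>0$ and a deterministic algorithm with the following property. Let $M$ be $\nu$-incoherent, let $k\ge0$ be an integer, and suppose
$$\nu\,(k+\log n)\le c\,p. \tag{1}$$
With probability at least $1-n^{-10}$ over $\Omega$, the following holds simultaneously for all $\xi>0$ and all data
$$Y=P_\Omega M+N+B,$$
where $N$ and $B$ are supported on $\Omega$ and the support of $B$ has degree at most $k$. On input $(\Omega,Y,p,\nu,k,\xi)$, the algorithm returns $\widehat M$ with
$$\|\widehat M-M\|_F\le C\Big(\frac{\|N\|_F}{\sqrt p}+\xi\Big). \tag{2}$$
If $k=0$, the same output also satisfies
$$\|\widehat M-M\|_F\le C\Big(\frac{\sqrt{\nu n_0}\,\|N\|}{p}+\xi\Big). \tag{3}$$
For rational input, the running time is polynomial in $n$, the input length and $\log(2+1/\xi)$.

**Corollary 2.** Let $M$ be $\nu$-incoherent, let $N_0$ be any fixed matrix, and let $p\ge C\nu\log n$. Run the algorithm on $P_\Omega(M+N_0)$ with $k=\lceil12\log n\rceil$. With probability at least $1-3n^{-10}$,
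$$\|\widehat M-M\|_F\le C(\|N_0\|_F+\xi).$$

Taking $\xi=\Delta$ gives the $O(\Delta)$ guarantee left open in [K+]. Section 6 shows that (1) and (2) are optimal up to constants.

The algorithm needs neither the rank nor the noise level, and $\nu$ may be set to the largest value allowed by (1). If an output of rank $r=\operatorname{rank}M$ is wanted, truncating the SVD of $\widehat M$ at most doubles the error. Bound (3) removes the condition number and the small-noise assumption of [KMO], at the cost of a factor $\sqrt\mu$.

The algorithm solves semidefinite programs, so it is slower than that of [K+]. We have not optimized constants.

### 1.4 Ideas and credit

MatrixIRLS [KM] solves a sequence of least squares problems whose weights come from a smoothed log-determinant, a rank surrogate that goes back to [FHB]. In the singular bases of the current iterate $X$, its weight operator multiplies entry $(a,b)$ by
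$$\big(\max(\sigma_a,\epsilon)\max(\sigma_b,\epsilon)\big)^{-1}. \tag{4}$$
Up to constants, it therefore measures the next iterate against both smoothed Gram matrices, $XX^T+\epsilon^2\mathrm{Id}$ and $X^TX+\epsilon^2\mathrm{Id}$. The paper [KM] proves local convergence for exact data. We use its idea in the algorithm, and a similar operator appears in the sampling inequality.

1. **In the algorithm.** We measure each row and column of the next iterate separately against the smoothed Gram matrices. We also replace $\epsilon^2\mathrm{Id}$ by a matrix chosen by the convex program. This keeps the part of the error normal to the low-rank manifold spread out.
2. **In the sampling inequality.** The Hessian of the smoothed log-determinant, which has the form (4), controls every single entry of a perturbation. This gives short descriptions of all spread-out errors.

The entrywise strong convexity of the log-determinant is due to Christiano [Ch]; see also [MHT]. Charging all approximation scales to one potential is the principle of Burstein, Iosevich and Krause [BIK], who use it for bounded orthonormal systems. Our level-set argument is in the style of [HR]. Trimming residuals by rows and columns appears in [YPCC]. Apart from the ellipsoid method and textbook facts, everything we use is proved below.

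## 2. The algorithm

Write $Z\lhd S$ if $zz^T\preceq S$ for every row $z$ of $Z$, viewed as a column vector. For positive definite $S$ this says $z^TS^{-1}z\le1$. Define
$$\psi_X(W)=\min\big\{\operatorname{tr}S+\operatorname{tr}S':\ S,S'\succeq0,\ \ W\lhd2\nu(X^TX+S),\ \ W^T\lhd2\nu(XX^T+S')\big\}.$$
By Schur complements, these constraints are linear matrix inequalities in $(W,S,S')$.

Set $\lambda=1/9600$ and $X=0$. Repeat the following steps
$$K=\big\lceil\log_2\big(n+\|Y\|_F^2/(p\xi^2)\big)\big\rceil$$
times, and output the final $X$.

1. **Trim.** Start with $\Gamma=\emptyset$. Scan the positions $e\in\Omega$ in decreasing order of $|Y_e-X_e|$. Add $e$ to $\Gamma$ if both of its lines currently contain fewer than $2k$ elements of $\Gamma$.
2. **Solve.** Replace $X$ by a matrix $X^+$ that minimizes, up to additive error $\xi^2$, the convex function
$$W\longmapsto \frac1p\|P_{\Omega\setminus\Gamma}(W-Y)\|_F^2+\lambda\,\psi_X(W). \tag{5}$$

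Every iteration uses the same sample.

## 3. An error measure

Let $\rho(Z)=\min\{\operatorname{tr}S:Z\lhd S\}$. We need three elementary facts.

**(F1)** If $Z\lhd S$, then $Z_{ij}=\langle g_i,h_j\rangle$ for vectors with $|g_i|\le1$ and $|h_j|^2=S_{jj}$.

Indeed, row $i$ equals $S^{1/2}g_i$ for some $g_i$ with $|g_i|\le1$, and we take $h_j=S^{1/2}e_j$. In particular $Z_{ij}^2\le S_{jj}$. If $Z$ has $n_1$ rows, the factorization also gives $\|Z\|_*^2\le n_1\operatorname{tr}S$.

**(F2)** $\rho(Z-Z')\le2\rho(Z)+2\rho(Z')$.

This follows from $(z-z')(z-z')^T\preceq2zz^T+2z'z'^T$.

**(F3)** $P_UZ\lhd\nu Z^TZ$ and $P_VZ^T\lhd\nu ZZ^T$.

Indeed, row $i$ of $P_UZ$ is $Z^Tu$, where $u=P_Ue_i$ satisfies $uu^T\preceq\nu\,\mathrm{Id}$. The other claim is symmetric.

We measure errors by
$$\mathcal E(D)=\|D\|_F^2+\frac{\rho(DQ_V)+\rho(D^TQ_U)}{32\nu}.$$
This function is homogeneous of degree two, and $\mathcal E(\pm M)=\|M\|_F^2$. It depends on $M$ and appears only in the analysis.

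**Lemma 3.** For all matrices $X,W,D$:

(a) $\psi_X(M)\le2\|X-M\|_F^2$.

(b) $\mathcal E(W-M)\le\|W-M\|_F^2+\frac18\|X-M\|_F^2+\frac1{16}\psi_X(W)$.

(c) If $\Gamma$ has degree at most $d$, then $\|P_\Gamma D\|_F^2\le64d\nu\,\mathcal E(D)$.

(d) $\|D\|_*^2\le64\nu n_0\,\mathcal E(D)$.

*Proof.* Put $D_0=X-M$.

(a) By (F3), $M=P_UM\lhd\nu M^TM$. Also $M^TM\preceq2(X^TX+D_0^TD_0)$. So $S=D_0^TD_0$ is feasible, and likewise $S'=D_0D_0^T$.

(b) Let $S,S'$ attain $\psi_X(W)$. Since $MQ_V=0$,
$$(W-M)Q_V=WQ_V\lhd2\nu\,Q_V(X^TX+S)Q_V.$$
As $XQ_V=D_0Q_V$, the matrix on the right has trace at most $2\nu(\|D_0\|_F^2+\operatorname{tr}S)$. Add the transposed estimate and divide by $32\nu$.

(c) Let $S$ attain $\rho(DQ_V)$. From $D=DP_V+DQ_V$ and (F1),
$$D_{ij}^2\le2\nu\,|D^Te_i|^2+2S_{jj}.$$
Summing over $\Gamma$ gives at most $2d\big(\nu\|D\|_F^2+\rho(DQ_V)\big)\le64d\nu\,\mathcal E(D)$.

(d) By symmetry assume $n_0=n_1$. The rank of $M$ is $\operatorname{tr}P_U\le\nu n_0$. Hence, by (F1),
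$$\|D\|_*^2\le2\|DP_V\|_*^2+2\|DQ_V\|_*^2\le2\nu n_0\|D\|_F^2+2n_0\,\rho(DQ_V).\qquad\square$$

## 4. A uniform sampling inequality

**Theorem 4.** Let $M$ be $\nu$-incoherent and $0<p\le1$. With probability at least $1-n^{-10}$, every $D\in\mathbb R^{n_1\times n_2}$ satisfies
$$p\|D\|_F^2\le300\,\|P_\Omega D\|_F^2+C_1\,\nu\log n\;\mathcal E(D), \tag{6}$$
where $C_1$ is an absolute constant.

The plan is to describe a normalized $D$ to entrywise accuracy about $2^{-s}$ using $m_s$ symbols, where $\sum_s4^{-s}m_s=O(1)$. A union bound over descriptions then costs only one factor of $\log n$.

Throughout this section, $J=\lceil\log_2n\rceil$ and $\tau=2^{-J-2}$.

### 4.1 Short descriptions from a potential

Let $\mathcal K$ be a nonempty closed convex set of matrices, and let $\Phi$ be differentiable and nonnegative on $\mathcal K$. Call $(\mathcal K,\Phi)$ *admissible* if
$$\Phi(G')\ge\Phi(G)+\langle\nabla\Phi(G),G'-G\rangle+\|G'-G\|_\infty^2\qquad\text{for all }G,G'\in\mathcal K. \tag{7}$$

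A *hint* is a pair $(e,a)$, where $e$ is a position and $a\in\tau\mathbb Z\cap[-1,1]$. A matrix $G$ *satisfies* the hint if $|G_e-a|\le\tau$.

For a set $L$ of hints, let $\mathcal K[L]$ be the minimizer of $\Phi$ among the elements of $\mathcal K$ that satisfy all hints in $L$. If there is such an element, then by (7) the minimizer exists and is unique.

**Lemma 5.** Let $(\mathcal K,\Phi)$ be admissible, and let $G\in\mathcal K$ with $\|G\|_\infty\le1$. There are sets of hints $L_0,\dots,L_J$ such that
$$\|G-\mathcal K[L_s]\|_\infty\le2^{-s}\quad(0\le s\le J),\qquad \sum_{s=0}^J4^{-s}|L_s|\le6\,\Phi(G).$$

*Proof.* Start with $L=\emptyset$ and run stages $s=0,\dots,J$. In stage $s$, as long as some position $e$ has $|G_e-\mathcal K[L]_e|>2^{-s}$, add to $L$ a hint $(e,a)$ that $G$ satisfies. Let $L_s$ be the set at the end of the stage.

Since $G$ satisfies every hint, $0\le\Phi(\mathcal K[L])\le\Phi(G)$ at all times.

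Suppose a hint $(e,a)$ added in stage $s$ changes the minimizer from $G_1$ to $G_2$. Then $|(G_2)_e-G_e|\le2\tau\le2^{-s-1}$, so $\|G_2-G_1\|_\infty\ge2^{-s-1}$. The matrix $G_2$ satisfies the old hints, so optimality of $G_1$ gives $\langle\nabla\Phi(G_1),G_2-G_1\rangle\ge0$. By (7),
$$\Phi(G_2)\ge\Phi(G_1)+4^{-s-1}.$$

Thus every stage ends. If stage $s$ adds $q_s$ hints, then $\sum_s4^{-s}q_s\le4\Phi(G)$. Finally,
$$\sum_s4^{-s}|L_s|\le\sum_uq_u\sum_{s\ge u}4^{-s}\le\tfrac{16}3\,\Phi(G).\qquad\square$$

**Lemma 6.** The following pairs are admissible.

(a) The tangent space $T=\{E:Q_UEQ_V=0\}$, with $\Phi_T(E)=2\nu\|E\|_F^2$. Moreover $\|E\|_\infty^2\le\Phi_T(E)$ on $T$.

(b) For a finite set $I$, the set $\mathcal K_I=\{G\in\mathbb R^{I\times I}:G\succeq0,\ G_{vv}\le1\text{ for all }v\}$, with
$$\Phi_I(G)=8\big(|I|\log2-\log\det(\mathrm{Id}+G)\big).$$
Moreover $\|G\|_\infty\le1$ and $\Phi_I(G)\le6|I|$ on $\mathcal K_I$.

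*Proof.* (a) Every $E\in T$ is the orthogonal sum $P_UE+Q_UEP_V$. Hence
$$|E_{ij}|\le\sqrt\nu\,\big(\|P_UE\|_F+\|Q_UEP_V\|_F\big)\le\sqrt{2\nu}\,\|E\|_F.$$
Since $\Phi_T$ is quadratic, (7) follows.

(b) Put $\Sigma=\mathrm{Id}+G$. Hadamard's inequality gives $1\le\det\Sigma\le2^{|I|}$, so $0\le\Phi_I\le6|I|$. The second derivative of $\Phi_I$ in a symmetric direction $H$ is
$$8\,\|\Sigma^{-1/2}H\Sigma^{-1/2}\|_F^2.$$
Up to constants, this is the quadratic form of the weight operator (4) with $\epsilon=1$. For all $u,v\in I$,
$$|H_{uv}|=\big|(\Sigma^{1/2}e_u)^T\,\Sigma^{-1/2}H\Sigma^{-1/2}\,(\Sigma^{1/2}e_v)\big|\le2\,\|\Sigma^{-1/2}H\Sigma^{-1/2}\|_F,$$
because $|\Sigma^{1/2}e_u|^2=\Sigma_{uu}\le2$. So the second derivative is at least $2\|H\|_\infty^2$ throughout $\mathcal K_I$. Taylor's theorem gives (7). $\square$

### 4.2 Describing an arbitrary error

**Lemma 7.** There are an absolute constant $\alpha$ and families of matrices $\mathcal F_0,\mathcal F_1,\dots$, depending only on $M$ and $\nu$, with $|\mathcal F_m|\le n^{\alpha m}$ and the following property. If $64\nu\,\mathcal E(D)\le1$, then $\|D\|_\infty\le2$, and there are integers $m_s\ge0$ and matrices $F_s\in\mathcal F_{m_s}$ such that
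$$\|D-F_s\|_\infty\le2\cdot2^{-s}\quad(0\le s\le J),\qquad\sum_{s=0}^J4^{-s}m_s\le444.$$

*Proof.* **Step 1: tangent and normal parts.** Write $D=E+Z$, where $Z=Q_UDQ_V$ and $E$ is the orthogonal projection of $D$ onto $T$. Then $\Phi_T(E)\le2\nu\|D\|_F^2\le1$, so $\|E\|_\infty\le1$.

Since $Z=DQ_V-P_UDQ_V$, facts (F2) and (F3) give
$$\rho(Z)\le2\rho(DQ_V)+2\nu\|D\|_F^2.$$
Adding the transposed bound yields $\rho(Z)+\rho(Z^T)\le64\nu\,\mathcal E(D)\le1$.

Apply (F1) to $Z$ and to $Z^T$. We obtain a weight $w_v\ge0$ for each of the $n$ lines, with $\sum_vw_v\le1$, and two factorizations
$$Z_{ij}=\langle g_i,h_j\rangle=\langle h_i',g_j'\rangle,\qquad|g_i|,|g_j'|\le1,\quad|h_j|^2=w_j,\quad|h_i'|^2=w_i.$$
Here rows $i$ and columns $j$ are regarded as distinct lines. In particular $Z_{ij}^2\le\min(w_i,w_j)\le1$, so $\|D\|_\infty\le2$.

**Step 2: rectangles.** Give line $v$ the level $\ell(v)=t$ if $4^{-t-1}<w_v\le4^{-t}$, and level $\infty$ if $w_v=0$. Let $I_t=\{v:\ell(v)\le t\}$. Then
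$$\sum_{t\ge0}4^{-t}|I_t|=\tfrac43\sum_v4^{-\ell(v)}\le\tfrac{16}3\sum_vw_v\le6. \tag{8}$$
Define the pairwise disjoint rectangles
$$R_{t,1}=\{(i,j):\ell(i)\le t=\ell(j)\},\qquad R_{t,2}=\{(i,j):\ell(j)<t=\ell(i)\}.$$
A position outside all rectangles with $t\le s$ has a line of level greater than $s$. At such a position $|Z_{ij}|\le2^{-s}$.

Assign the vector $g_i$ to each row $i\in I_t$, the vector $2^th_j$ to each column $j$ of level $t$, and zero to the other columns in $I_t$. These vectors have length at most one, so their Gram matrix $G^{t,1}$ lies in $\mathcal K_{I_t}$. Define $G^{t,2}\in\mathcal K_{I_t}$ symmetrically from the second factorization. Then
$$Z_{ij}=2^{-t}G^{t,b}_{ij}\qquad\text{for }(i,j)\in R_{t,b},\ b\in\{1,2\}. \tag{9}$$

**Step 3: the families.** A *description* is a set of symbols of three kinds:

- labels $(v,t)$, declaring that line $v$ has level $t\le J$;
- hints for $T$;
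- hints tagged by $(t,b)$ with $t\le J$ and $b\in\{1,2\}$, whose position is a pair of lines.

To decode a description, give unlabelled lines level $\infty$ and form the sets $I_t$ and $R_{t,b}$ from the labels. Let $L$ be the hints for $T$, and $L^{t,b}$ the hints tagged $(t,b)$. Start with the matrix $T[L]$. At each $(i,j)\in R_{t,b}$, add $2^{-t}\,\mathcal K_{I_t}[L^{t,b}]_{ij}$. If the labels conflict or any of these objects is undefined, decode to zero.

Let $\mathcal F_m$ consist of the matrices decoded from descriptions with $m$ symbols. The number of possible symbols is at most
$$n(J+1)+(2J+3)\,n^2\,(2^{J+3}+1)\le n^\alpha$$
for an absolute constant $\alpha$. Hence $|\mathcal F_m|\le n^{\alpha m}$.

**Step 4: describing $D$.** Apply Lemma 5 to $E$ and to each $G^{t,b}$ with $t\le J$, obtaining hint sets $L_s$ and $L_s^{t,b}$. The description at scale $s$ consists of:

- the true labels of the lines in $I_s$;
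- the hints $L_s$;
- the hints $L^{t,b}_{s-t}$ for all $t\le s$ and $b\in\{1,2\}$.

Let $m_s$ be its size and $F_s$ its decoding.

For $t\le s$, the decoded sets $I_t$ and $R_{t,b}$ are the true ones. For $t>s$, the decoded rectangles are empty. So $E$ is approximated entrywise within $2^{-s}$. By (9), $Z$ is approximated within $2^{-t}2^{-(s-t)}=2^{-s}$ on the decoded rectangles, and by Step 2 within $2^{-s}$ elsewhere. Thus $\|D-F_s\|_\infty\le2\cdot2^{-s}$.

Finally, Lemmas 5 and 6 and inequality (8) give
$$\sum_s4^{-s}m_s\le\sum_s4^{-s}|I_s|+6\,\Phi_T(E)+\sum_{t,b}4^{-t}\cdot36\,|I_t|\le6+6+432.\qquad\square$$

### 4.3 Proof of Theorem 4

For a fixed set $A$ of positions,
$$\mathbb E\,e^{-|A\cap\Omega|}\le e^{-(1-1/e)p|A|}\le e^{-p|A|/2}.$$
By Markov's inequality, $p|A|\le2|A\cap\Omega|+2u$ except with probability at most $e^{-u}$.

Apply this with $u=(\alpha+13)(m+1)\log n$ to every set
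$$A(F,s)=\{e:|F_e|\ge3\cdot2^{-s}\},\qquad m\ge0,\quad F\in\mathcal F_m,\quad0\le s\le J.$$
These sets do not depend on $\Omega$. Since $J+1\le n$, the total failure probability is at most
$$(J+1)\sum_{m\ge0}n^{\alpha m}\,n^{-(\alpha+13)(m+1)}\le n^{-10}.$$
Assume that no failure occurs.

Let $D\ne0$. By homogeneity we may assume $64\nu\,\mathcal E(D)=1$. Take $F_s$ and $m_s$ from Lemma 7, and put $A_s=A(F_s,s)$. Then
$$\{e:|D_e|\ge5\cdot2^{-s}\}\subseteq A_s\subseteq\{e:|D_e|\ge2^{-s}\}. \tag{10}$$

Entries with $|D_e|<5\cdot2^{-J}$ contribute at most $25n_1n_2/n^2\le7$ to $\|D\|_F^2$. For any other entry, let $s$ be least with $|D_e|\ge5\cdot2^{-s}$. Since $\|D\|_\infty\le2$, we have $s\ge1$ and hence $|D_e|<10\cdot2^{-s}$. The first inclusion in (10) therefore gives
$$\|D\|_F^2\le7+100\sum_s4^{-s}|A_s|.$$
The second inclusion gives
$$\sum_s4^{-s}|A_s\cap\Omega|\le\sum_{e\in\Omega}\ \sum_{s:\,2^{-s}\le|D_e|}4^{-s}\le\tfrac43\|P_\Omega D\|_F^2.$$
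Combining these with the bounds on $p|A_s|$,
$$p\|D\|_F^2\le7+\tfrac{800}3\|P_\Omega D\|_F^2+200(\alpha+13)\log n\sum_s4^{-s}(m_s+1).$$
The last sum is at most $446$. This proves (6). $\square$

## 5. Proof of Theorem 1

Fix a sample $\Omega$ for which (6) holds. The rest of the proof is deterministic, so $N$ and $B$ may depend on $\Omega$.

Let $\Lambda$ be the support of $B$, and put $\theta=\nu(k+\log n)/p\le c$. By (6) and Lemma 3(c), there is an absolute constant $C_2$ such that, for every $D$ and every $\Gamma$ of degree at most $2k$,
$$\|D\|_F^2\le\frac{300}p\|P_{\Omega\setminus\Gamma}D\|_F^2+C_2\,\theta\,\mathcal E(D). \tag{11}$$
Choose $c$ so that $C_2c\le\frac14$ and $1200\cdot960\,c\le\frac18$.

Consider one iteration, with trimmed set $\Gamma$, which has degree at most $2k$. Write
$$D_0=X-M,\qquad D=X^+-M,\qquad H=P_{\Omega\setminus\Gamma}(Y-M).$$
Thus $H$ is the total perturbation that survives trimming.

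### 5.1 Trimming

**Lemma 8.** $\|H\|_F^2\le6\|N\|_F^2+960\,k\nu\,\mathcal E(D_0)$.

*Proof.* If $k=0$, then $H=N$. Suppose $k\ge1$, and put $y_e=Y_e-X_e$ for $e\in\Omega$.

Each $e\in\Lambda\setminus\Gamma$ was rejected because one of its lines already held $2k$ elements $f$ of $\Gamma$. All of them have $|y_f|\ge|y_e|$, and at least $k$ of them lie outside $\Lambda$. Hence $ky_e^2$ is at most the sum of $y_f^2$ over the elements of $\Gamma\setminus\Lambda$ in that line.

Each line is used in this way by at most $k$ positions $e$, and each $f$ lies in two lines. Therefore
$$\sum_{e\in\Lambda\setminus\Gamma}y_e^2\le2\sum_{f\in\Gamma\setminus\Lambda}y_f^2.$$
On $\Gamma\setminus\Lambda$ we have $y=N-D_0$. On $\Lambda\setminus\Gamma$ we have $H=y+D_0$. It follows that
$$\|P_{\Lambda\setminus\Gamma}H\|_F\le\sqrt2\,\|P_\Gamma N\|_F+\sqrt2\,\|P_\Gamma D_0\|_F+\|P_\Lambda D_0\|_F.$$
Squaring and using Lemma 3(c),
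$$\|P_{\Lambda\setminus\Gamma}H\|_F^2\le6\|P_\Gamma N\|_F^2+(6\cdot128+3\cdot64)\,k\nu\,\mathcal E(D_0).$$
On the remaining positions of $\Omega\setminus\Gamma$, we have $H=N$. $\square$

### 5.2 Contraction

Let $q=\|P_{\Omega\setminus\Gamma}D\|_F^2/p$. Compare the values of (5) at $X^+$ and at $M$, and use Lemma 3(a). This gives
$$q+\lambda\psi_X(X^+)\le\frac2p\langle H,D\rangle+2\lambda\|D_0\|_F^2+\xi^2. \tag{12}$$
Lemma 3(b) and (11), together with $600\lambda=\frac1{16}$, give
$$\tfrac34\,\mathcal E(D)\le600\Big(\frac q2+\lambda\psi_X(X^+)\Big)+\tfrac18\|D_0\|_F^2.$$
Inserting (12), we obtain
$$\tfrac34\,\mathcal E(D)\le\tfrac14\,\mathcal E(D_0)+600(\zeta+\xi^2),\qquad\text{where }\zeta=\frac2p\langle H,D\rangle-\frac q2. \tag{13}$$

Since $H$ is supported on $\Omega\setminus\Gamma$, we have $\zeta\le2\|H\|_F^2/p$. By Lemma 8 and the choice of $c$,
$$600\,\zeta\le7200\,\|N\|_F^2/p+\tfrac18\,\mathcal E(D_0).$$
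Thus (13) yields
$$\mathcal E(D)\le\tfrac12\,\mathcal E(D_0)+C(\eta^2+\xi^2) \tag{14}$$
with $\eta=\|N\|_F/\sqrt p$.

If $k=0$, then $H=N$. Put $\eta'=\sqrt{\nu n_0}\,\|N\|/p$. By Lemma 3(d),
$$600\,\zeta\le\frac{1200}p\|N\|\,\|D\|_*\le9600\,\eta'\sqrt{\mathcal E(D)}\le\tfrac14\,\mathcal E(D)+C\eta'^2.$$
So in this case (14) also holds with $\eta'$ in place of $\eta$.

### 5.3 The final error

The initial error is $\mathcal E(-M)=\|M\|_F^2$. Iterating (14) gives
$$\|\widehat M-M\|_F^2\le2^{-K}\|M\|_F^2+2C(\eta^2+\xi^2),$$
and the same with $\eta'$ when $k=0$.

Apply (11) with $D=M$ and $\Gamma=\Lambda$. Since $M=Y-N$ on $\Omega\setminus\Lambda$,
$$\|M\|_F^2\le\frac{400}p\|P_{\Omega\setminus\Lambda}M\|_F^2\le\frac{800}p\big(\|Y\|_F^2+\|N\|_F^2\big).$$
By the choice of $K$,
$$2^{-K}\|M\|_F^2\le800\Big(\xi^2+\frac{\|N\|_F^2}{np}\Big).$$
The last fraction is at most $\eta^2$. It is also at most $\|N\|^2/p\le\eta'^2$, because $\nu n_0\ge1$. This proves (2) and (3).

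### 5.4 Running time

Treat (5) as a convex program in $(W,S,S')$, and put $\beta=\|Y\|_F^2/p$. The origin is feasible with value at most $\beta$. So we may add the constraint
$$\operatorname{tr}S+\operatorname{tr}S'\le\beta/\lambda+2n$$
without changing the optimum. The feasible set is then bounded, since
$$\|W\|_F^2\le2n\big(\|X\|_F^2+\beta/\lambda+2n\big). \tag{15}$$
It also contains the Euclidean ball of radius $\nu/2$ about $(0,\mathrm{Id},\mathrm{Id})$.

With these explicit inner and outer balls, the ellipsoid method [GLS] finds a feasible point within $\xi^2/2$ of the optimum in polynomial time. Move this point slightly towards the centre of the inner ball and round it to a dyadic grid. This preserves feasibility and costs at most another $\xi^2/2$. It requires $O(\log(n+\beta+1/p+1/\xi+\|X\|_F))$ bits per entry.

By (15), $\log(2+\|X\|_F)$ grows by $O(\log(n+\beta))$ per iteration. Hence all $K$ iterations together take polynomial time. This completes the proof of Theorem 1. $\square$

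**Remark (robust PCA).** For $p=1$, inequality (6) holds trivially with $C_1=0$. The same proof then gives error $C(\|N\|_F+\xi)$ deterministically, assuming only $\nu k\le c$.

## 6. Noise fixed in advance, and optimality

We use one tail bound. Suppose $x$ is a sum of independent $[0,1]$-valued random variables with $\mathbb Ex\le u$. Then $\mathbb Ee^x\le e^{(e-1)u}$, so
$$\Pr(x>12u)\le e^{-10u}. \tag{16}$$

**Proof of Corollary 2.** Let $\Delta=\|N_0\|_F$. We may assume $\Delta>0$. Call a position $e$ *large* if $(N_0)_e^2>p\Delta^2/\log n$. There are at most $(\log n)/p$ large positions. Write $P_\Omega N_0=B+N$, where $B$ is the part on the large positions.

Consider the number of observed large positions, and the quantity $\|N\|_F^2\log n/(p\Delta^2)$. Each is a sum of independent $[0,1]$-valued variables, with total mean at most $\log n$. By (16), with probability at least $1-2n^{-10}$, the matrix $B$ has at most $12\log n\le k$ nonzero entries and $\|N\|_F^2\le12p\Delta^2$.

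Condition (1) holds when the constant in $p\ge C\nu\log n$ is large enough. Now apply (2). $\square$

**Optimality.** Let $d=1/\nu$ be an integer with $rd\le n_0$. Following [CT], let $M$ consist of $r$ all-ones $d\times d$ diagonal blocks, padded with zeros. This matrix has rank $r$ and is $\nu$-incoherent. So are all the modifications below.

*Sample size.* Negate one row of one block. With probability $(1-p)^d$, the noiseless observations do not change. Recovery to arbitrary accuracy with failure probability $n^{-10}$ therefore requires $(1-p)^d\le2n^{-10}$. For $p\le\frac12$, this forces $p\ge4\nu\log n$.

*Outliers.* Let $p\ge\nu\log n$, and negate one whole block. By (16), with probability at least $1-n^{-9}$, the observed positions in that block have degree at most $12p/\nu$. If $k\ge12p/\nu$, outliers can then turn the observations of one matrix into those of the other. So $k=O(p/\nu)$ is necessary.

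*Error.* For $0<t<1$, the data $P_\Omega M$ arise from both matrices $(1\pm t)M$, with noise $N=\mp tP_\Omega M$. By Markov's inequality, $\|P_\Omega M\|_F\le2\sqrt p\,\|M\|_F$ with probability at least $\frac34$. On that event, every estimator has error at least
$$t\|M\|_F\ge\frac{\|N\|_F}{2\sqrt p}$$
on one of the two matrices.

Thus both terms in (1), and the bound (2), are optimal up to absolute constants.
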